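\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sC}{\mathsf C}
\newcommand{\sG}{\mathsf G}
\newcommand{\sr}{\mathsf r}
\newcommand{\bm}{\mathbf m}

\title[Exponentially many free boundary minimal surfaces]{Exponentially many free boundary minimal surfaces in the unit $3$-ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A. Folha, F. Pacard and T. Zolotareva doubled the horizontal disk to obtain free boundary minimal surfaces in $B^3$ of genus $0$ and $1$ with many boundary components. We construct doublings with any genus $g\ge0$ and any number $n\ge1$ of boundary components, provided $g+n$ is large. For each $(g,n)$ we obtain at least $\lfloor 1.46^g\rfloor$, and at least $\frac1{2(g+n)}\binom{g+n}{g}$, pairwise non congruent surfaces of area less than $2\pi$. The previous lower bound was linear in $g$. As $g+n$ tends to infinity, all these surfaces converge to a double disk on compact subsets of the open ball.
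\end{abstract}

\maketitle

\section{Introduction and statement of the results.}

By a \emph{free boundary minimal surface} we mean a compact minimal surface, properly embedded in the closure of the unit ball $B^3$, which is orthogonal to $S^2$ along its boundary. Two of them are \emph{congruent} if they differ by an element of $O(3)$. There is a single congruence class of disks \cite{Nit} and, by recent work of D. Parise and J. Zhu \cite{PZ}, a single class of annuli. Our subject is the number of classes when the topology is large.

\medskip

A. Fraser and R. Schoen \cite{FS} related these surfaces to the Steklov eigenvalue problem and studied the case of genus $0$. A. Folha, F. Pacard and T. Zolotareva \cite{FPZ} joined two copies of the horizontal disk by $n$ half-catenoidal bridges placed at the roots of unity, with or without a catenoidal neck at the origin. For large $n$, this gives one surface of genus $0$ and one of genus $1$. Non congruent surfaces with the same topology and the same symmetry group were found in \cite{CSW}.

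Denote by $\mathcal N(g,n)$ the number of congruence classes of free boundary minimal surfaces with genus $g$, with $n$ boundary components and with area less than $2\pi$. Using equivariant eigenvalue optimization, M. Karpukhin, R. Kusner, P. McGrath and D. Stern \cite[Theorem 1.2]{KKMS} proved that $\mathcal N(g,n)\ge1$ for all $g\ge0$, $n\ge1$, and that
\[
\mathcal N(g,n)\ge\Big\lfloor\frac{g-2}{4}\Big\rfloor+1\qquad\text{for } n\ge2 .
\]
The areas of their surfaces, and their convergence to a double disk, are studied in \cite{KMS}. To our knowledge, no lower bound growing faster than linearly in $g$ was known, even without the restriction on the area. We prove the following.

\begin{theorem}\label{thm:count}
There exists $N_0$ such that, for all $g\ge0$ and $n\ge1$ with $g+n\ge N_0$,
\[
\mathcal N(g,n)\ \ge\ \max\left\{\lfloor 1.46^{\,g}\rfloor,\ \frac1{2(g+n)}\binom{g+n}{g}\right\}.
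\]
\end{theorem}

Together with \cite{KKMS}, this gives $\mathcal N(g,n)\ge c\,1.46^g$ for every topological type, connected boundary included, with an absolute constant $c>0$. For fixed $g$, it gives $\mathcal N(g,n)\ge c_g\,n^{g-1}$.

\medskip

The surfaces are indexed by cyclic words $\bm$ in the letters $1,2,4$, which describe what one meets when going around the equator. A letter $1$ stands for a bridge, a letter $2$ for a neck close to the equator, and a letter $4$ for two such necks, one behind the other. A word is \emph{admissible} if it contains a $1$ and obeys two rules:
\begin{itemize}
\item the letters adjacent to a $4$ are $2$'s;
\item a $4$ and a $1$ are always separated by at least $10^5$ letters.
\end{itemize}
In particular, every word in $1$ and $2$ which contains a $1$ is admissible. Let $n$ be the number of $1$'s and let $N$ be the sum of the letters. Define $g$ by $N=2g+n$.

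\begin{theorem}\label{thm:words}
To each admissible word $\bm$ with $N$ large enough, one can associate a free boundary minimal surface $\Sigma_\bm$ in such a way that the following holds.
\begin{enumerate}
\item $\Sigma_\bm$ has genus $g$ and $n$ boundary components, and it is symmetric with respect to the plane $x_3=0$. Its area is $2\pi-e^{-N+O(\log N)}$.
\item As $N\to\infty$, $\Sigma_\bm$ converges smoothly, with multiplicity two, to the horizontal disk on compact subsets of $B^3$.
\item If $\Sigma_\bm$ and $\Sigma_{\bm'}$ are congruent, then $\bm$ and $\bm'$ agree up to cyclic permutation and reversal. If no nontrivial such operation preserves $\bm$, then the symmetry group of $\Sigma_\bm$ has order two.
\end{enumerate}
\end{theorem}

Thus the convergence statement of \cite{FPZ} holds in every genus, and with no puncture at the origin. The rotational symmetry of \cite{FPZ} is given up, since we must allow words which have none. (A surface with no symmetry at all, of genus $0$ and area larger than $2\pi$, was recently obtained with computer assistance in \cite{PSW}.) We do not claim that $1.46$ is optimal and we prove no upper bound. For $g\le1$ our count is a single surface.

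\medskip

The gluing scheme is a version of the linearized doubling method of N. Kapouleas \cite{Kap} and of Kapouleas and McGrath \cite{KM}, to whom the form of the area expansion is also due. We carry it out in the coordinates of \cite{FPZ}. That necks balance like electric charges goes back to M. Traizet \cite{Tra}, and A. Chu and D. Stern \cite{CS} developed this point of view for doublings. Encoding an equilibrium of charges by a differential equation is an idea of Stieltjes \cite[Section 6.7]{Sze}. The new point is that the balancing equations have a solution for every admissible word.

\section{Plan of the paper.}

In section 3 we study equilibria of charges in the plane, and show that they cannot lie on the boundary of the region attached to a word. In section 4 we write down the matching conditions in the disk, and use this fact to compute their degree. Section 5 describes the approximate solutions and section 6 contains the linear analysis. In section 7 a fixed point argument shows that the exact conditions are exponentially close to those of section 4, and both theorems follow.

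\section{Balanced chains in the plane}

Fix $\kappa\ge1$ and set $\eta(q):=\kappa\Im q$. Consider a finite or infinite sequence of letters $m_c\in\{1,2,4\}$ which obeys the two rules above. A \emph{chain} attaches to each letter a \emph{low site} $q_c$, which is real if $m_c=1$. To each letter $4$ it also attaches a second site $p_c$, called a \emph{top}, of which $q_c$ is the \emph{base}. We require
\begin{itemize}
\item[(a)] $\Re q_{c+1}-\Re q_c\ge1$;
\item[(b)] $2/5\le\eta(q_c)\le5/8$ if $m_c\ne1$;
\item[(c)] $1\le\eta(p_c)\le10$;
\item[(d)] $|q_c-\Re p_c|\le\Im p_c\le|q_{c\pm1}-\Re p_c|$.
\end{itemize}
The \emph{disk} of a top $p$ is the disk with center $\Re p$ and radius $\Im p$. Let $Z$ be the set of all sites and their conjugates, so that a letter $m$ accounts for $m$ points of $Z$. The chain is \emph{balanced} if some meromorphic function $S$, real on the real axis, satisfies
\begin{equation}\label{ric}
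S'=-\sum_{q\in Z}\frac1{(\zeta-q)^2},\qquad
S'+S^2+1=\sum_{q\ \mathrm{site}}\frac{4\,\eta(q)}{(\zeta-q)(\zeta-\bar q)} .
\end{equation}

\subsection{Three identities}

Let $p$ be a non real site, and put $Y:=\Im p$, $k:=\eta(p)$. Write any other site as $q=\Re p+Y(\xi+iy)$, and put $\eta:=\eta(q)=ky$. Give $q$ the weight $w=1/2$ if it is real and $w=1$ otherwise. Define
\begin{gather*}
e:=\xi^2+y^2-1,\qquad \Pi^{-1}:=e^2+4\xi^2=(\xi^2+1-y^2)^2+4\xi^2y^2,\qquad \sr:=e\Pi,\\
\sA:=2\Pi(\xi^2+1-y^2)=2\sr+4(1-y^2)\Pi,\qquad \sG:=\sr\sA+\Pi,\\
\sB:=(6+4\eta)\sr-12y^2(2\sr^2-\Pi),\\
\sC:=\sA-4k\sr+8ky^2(2\sr^2-\Pi)+(8+8\eta-64y^2\sr)\sG+16y^2\Pi\sA .
\end{gather*}
We write $\sA(p,q)$ and $\sr(p,q)$ when the sites need to be displayed. If $q$ is not real, then $\sA(q,p)=2y^2\sr(p,q)$. Since $\Pi\ge\sr^2$, we always have
\begin{equation}\label{Blow}
\sB\ge\sr\,(6+4\eta-12y^2\sr).
\end{equation}

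\begin{lemma}
In a balanced chain, summing over the sites $q\neq p$, we have
\begin{equation}\label{ids}
\sum w\sA=k-\tfrac12,\qquad \sum w\sB=Y^2-k^2-k+\tfrac34\le\tfrac34-k,\qquad \sum w\sC=0 .
\end{equation}
\end{lemma}

\begin{proof}
In the variable $z=(\zeta-\Re p)/Y$, write $YS=2z/(z^2+1)+T$. Set $D:=(z-\xi)^2+y^2$ and $V:=\sum4\eta/D$. Then \eqref{ric} reads
\[
(z^2+1)(T'+T^2+Y^2-V)+4zT+2=4k .
\]
Evaluating this equation and its first two derivatives at $z=i$ gives
\[
iT=k-\tfrac12,\qquad V-3T'=Y^2-k^2-k+\tfrac34,\qquad iT+2kT'+i(2T''-V')=0 .
\]
Up to a real constant, the site $q$ contributes $2w(z-\xi)/D$ to $T$. At $z=i$ we have $D=e-2i\xi$, so $\Re D^{-1}=\sr$ and $\Re D^{-2}=2\sr^2-\Pi$. For $l=1,2,3$, the real part of $(1+i\xi)D^{-l}$ is $-\sA/2$, $-\sG$ and $\Pi\sA/2-2\sr\sG$ respectively. Taking real parts gives the three identities. The inequality holds because $Y\le k$.
\end{proof}

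\subsection{The inequalities are strict}

\begin{proposition}\label{strict}
In a balanced chain, all the inequalities (a)--(d) are strict.
\end{proposition}

\begin{proof}
\emph{Step 1: signs.} Low sites have height at most $5/8$, and at most $5/8$ of the height of any top. Suppose that the center of the disk of $p_c$ were at or beyond $\Re q_{c\pm1}$. By (a), $q_{c\pm1}$ would be strictly closer to this center than $q_c$ is, contradicting (d). So the center lies between $\Re q_{c-1}$ and $\Re q_{c+1}$. Using (a) again, no low site other than the base lies in the open disk.

Between two tops $p,p'$, of heights $Y,Y'$, there is a low site, of height $y_0$ say, which is outside both open disks. Hence
\begin{equation}\label{tops}
|\Re p-\Re p'|\ge(Y^2-y_0^2)^{1/2}+(Y'^2-y_0^2)^{1/2}.
\end{equation}
It follows that $\sr(p,q)\ge0$ unless $q$ is the base of $p$, and that $\sA(p,q)\ge0$ unless $p$ is the base of $q$.

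If $q$ is the base of $p$, then $-1\le e\le0$. Therefore $\sA=(4\xi^2+2|e|)/(4\xi^2+e^2)\ge1$ and $\sA\ge2|\sr|$. By \eqref{ids}, every top has $k\ge3/2$. Low sites thus have at most $5/12$ of the height of any top, and \eqref{tops} gives
\begin{equation}\label{sep}
|\xi|\ge0.9\,(1+y)\qquad\text{when $p$ and $q$ are tops.}
\end{equation}

\emph{Step 2: condition (b).} Let $p$ be a non real low site. If it is not a base, then $k\ge1/2$ by \eqref{ids}. If it is the base of $q$, then $|\sr(q,p)|\le\frac12\sA(q,p)\le\frac12(\eta-\frac12)$. Since $\eta\ge3/2$, we get
\[
k\ge\tfrac12+\sA(p,q)\ge\tfrac12-k^2\,\frac{\eta-1/2}{\eta^2}\ge\tfrac12-\tfrac49k^2 .
\]
In both cases $k>5/12$.

We claim that $\sB>\max(\sA,0)$ for every $q$. If $q$ is a top, then $y>1$, so $\sr>0$ and $\sA<2\sr$. Moreover $\sA(q,p)\le\eta-\frac12$ and $\sA(q,p)\le2/(1-(5/12)^2)<3$. Thus $12y^2\sr=6\sA(q,p)\le4\eta+4$, and \eqref{Blow} gives $\sB\ge2\sr$. If $q$ is a low site, then $|\xi|\ge1/Y\ge8/5$, so $0<\sA\le\frac{178}{39}\sr$. Also $y^2\sr\le y/(2|\xi|)\le\eta/2$, so
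\begin{equation}\label{B19}
\sB\ge(6-2\eta)\sr\ge\tfrac{19}4\sr>\sA .
\end{equation}
This proves the claim. By \eqref{ids}, either there is no other site and $k=1/2$, or $k-\frac12<\frac34-k$. Hence $k<5/8$.

\emph{Step 3: condition (a).} Suppose that two consecutive low sites $p,q$ are at horizontal distance $1$. We may assume that $p$ is not a base, and that $p$ is real if one of the two is.

If $p$ is not real, then $k\ge1/2$, so $\sum w\sB/Y^2\le1$, and all the terms are positive. But
\[
\sr/Y^2=\tilde e/(\tilde e^2+4Y^2),\qquad \tilde e=1+(\Im q)^2-Y^2\in[\tfrac{39}{64},\tfrac{89}{64}],
\]
so $\sr/Y^2>0.3$. This contradicts \eqref{B19}.

If $p$ is real, the expansion of \eqref{ric} at $p$ gives
\[
\sum_{q'\ne p}w\,\tilde\sr\,\big(6+4\eta(q')-12(\Im q')^2\tilde\sr\big)=1,\qquad\tilde\sr:=|p-q'|^{-2}.
\]
We have $(\Im q')^2\tilde\sr\le\eta(q')/(2|\Re q'-p|)$. So the bracket is at least $19/4$ for low sites, and it is positive for tops, which are far from $p$. The term $q'=q$ alone exceeds $1$, again a contradiction.

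\emph{Step 4: conditions (c) and (d).} Let $p$ be a top. For a low site with $e\ge0$ we have $\xi^2\ge e$, so $0\le\sr\le1/4$. For another top, $\sr\le1/(4|\xi|)$ and \eqref{sep} give
\begin{equation}\label{r18}
0\le64y^2\sr\le18y^2/(1+y).
\end{equation}
In both cases $\sB\ge0$, by \eqref{Blow}. Since $\sum w\sB<0$, the base has $e<0$. So the first inequality in (d) is strict.

It remains to exclude two cases: $k=10$, and $e=0$ for the site of an adjacent letter $2$. In the second case that site has $\sA=1$, so $k\ge5/2$. We may therefore assume that $5/2\le k\le10$. Then low sites have $y\le1/4$ and other tops have $y\le4$. Set $\Phi:=3\sA+\frac{k-2}2\sB+\sC$, that is
\begin{multline*}
\Phi=(k-2)(2\eta-1)\sr+16(1-y^2)\Pi+(2k+12)y^2(2\sr^2-\Pi)\\
+(8+8\eta-64y^2\sr)\sG+16y^2\Pi\sA .
\end{multline*}
By \eqref{ids},
\begin{equation}\label{Theta}
\sum w\Phi\le-\tfrac12k^2+\tfrac{35}8k-\tfrac94 .
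\end{equation}
We now bound each term from below.

\smallskip
\emph{Low sites other than the base.} Here $(2k+28)y^2=2\eta y+28y^2<16$ and $64y^2\sr\le1$. Hence $\Phi\ge(k-2)(2\eta-1)\sr$. For a letter $2$ this is nonnegative. If moreover $e=0$, then
\[
\Phi=\frac{24-12y^2+\eta(8-2y)}{4(1-y^2)}>6.93 .
\]
For the base of another top, $\eta>5/12$ and $\sA\ge2\sr$ give $\Phi\ge-\frac{k-2}{12}\sA$. A real site at distance $\delta$ from $\Re p$ has $w\Phi\ge-400/\delta^2$. By (a) and the second rule, the real sites contribute at least $-800/(10^5-10)>-0.01$ in total.

\smallskip
\emph{Other tops.} By \eqref{r18}, $64y^2\sr\le15y\le8\eta$. Since $\sG\ge\Pi$, we get
\[
\Phi/\Pi\ge(k-2)(2\eta-1)e+24-16y^2+(2k+12)y^2(2\sr^2/\Pi-1)+8ky-64y^2\sr .
\]
If $y\le1$, then $64y^2\sr\le9y$, and the right hand side is at least $24+6y-28y^2>0$. If $y\ge1$, we use $y^2(1-\sr^2/\Pi)=4\xi^2y^2\Pi\le1$, together with $(k-2)(2\eta-1)\ge2$ and $e\ge\xi^2\ge3y$. The right hand side is then at least $6y+8ky-4k-15y>0$.

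\smallskip
\emph{The base.} Let $P:=(1-y^2)^2\Pi$. Since $\Pi^{-1}=(2+e)^2-4y^2$ and $y^2-1\le e\le0$, we have $15/64\le P\le1$. Moreover $|\sr|\le\Pi$ and $|\sr|\sA=2\Pi^2((1-y^2)^2-\xi^4)\le2\Pi P$, so that $\sG\ge(1-2P)\Pi\ge-\Pi$. Using $\sA\ge2|\sr|$ and $\Pi\le(16/15)^2$, we find
\[
(4k+24)\sr^2-64\sr\sG+16\Pi\sA\ge34\sr^2-32|\sr|\Pi\ge-9\Pi .
\]
Since $ky=\eta\le5/8$, it follows that
\[
\Phi\ge\Pi\,\big(\mu(k)+16(1-P)\big),\qquad \mu(k):=3-\frac{k-2}4-\frac{25(2k+37)}{64k^2}.
\]
The function $\mu$ is concave, with $\mu(5/2)=1/4$, $\mu(3)>0.88$, $\mu(7)>1$ and $\mu(10)>0$. In particular $0<\mu<3<16P$. As $\Pi\ge P$, we obtain $\Phi\ge\mu+(1-P)(16P-\mu)\ge\mu(k)$.

\smallskip
If $k=10$, the terms $\sA$ of the other bases add up to at most $17/2$. Hence $\sum w\Phi>-6$, whereas \eqref{Theta} gives $\sum w\Phi\le-17/2$. If an adjacent site has $e=0$, these terms add up to at most $k-5/2$, and \eqref{Theta} yields
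\[
\mu(k)+6.92\le-\tfrac5{12}k^2+4k-\tfrac{11}6 .
\]
The right hand side is always less than $7.77$, and it is less than $6.5$ outside $[3,7]$. The left hand side exceeds $7.8$ on $[3,7]$. This contradiction completes the proof.
\end{proof}

\section{Harmonic functions with singularities near the unit circle}

From now on $\bm$ is an admissible word with $m_1=1$, and $N$ is large. The constants $C$ depend neither on $\bm$ nor on the parameters introduced below.

Repeat $\bm$ periodically. Let $\mathcal C_\kappa$ be the set of chains with this sequence of letters such that $q_1=0$, a shift by one period translates the sites by $\pi N$, and (a)--(d) are strict. This is a bounded open subset of $\mathbb R^{N-1}$. We denote by $\zeta_1=0,\zeta_2,\dots,\zeta_{g+n}$ the sites in one period and by $w_j$ their weights.

\subsection{The matching conditions}

Given a chain in $\overline{\mathcal C_1}$, set $z_j:=e^{2i\zeta_j/N}$. Of these points, $n$ lie on $S^1$ and $g$ lie in the open unit disk $D^2$, within $20/N$ of $S^1$. Their mutual distances, and the distances from the interior ones to $S^1$, are at least $1/(CN)$.

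For $s\in[0,1]$ let
\[
R_s(z):=-2s\sum_{l\ge2}\frac{z^l}{l(l-s)},\qquad\text{so that}\qquad zR_s'-sR_s=2s\,(\log(1-z)+z).
\]
This function extends across $S^1\setminus\{1\}$. It satisfies $|R_s'|\le C(1+|\log(1-z)|)$ and $|R_s''|\le C/|1-z|$. Given $a\in\mathbb C$, and $t_j>0$ with $\sum w_jt_j=N/2$, we define
\[
f(z):=\sum_jw_jt_j\big(\log(z-z_j)+\log(1-\bar z_jz)+R_s(\bar z_jz)\big)+az,\qquad U:=\Re f .
\]
Away from the points $z_j$, we have on $S^1$
\begin{equation}\label{robin}
\partial_rU-sU=\tfrac N2+\Re(\epsilon z),\qquad\epsilon:=2s\sum_jw_jt_j\bar z_j+(1-s)a .
\end{equation}
Let $U_j$ be the limit of $U-t_j\log|z-z_j|$ at $z_j$. Let $f_j$ be $f-t_j\log(z-z_j)$ if $z_j\in D^2$, and $f$ with its $j$-th summand removed if $z_j\in S^1$. With one more parameter $\lambda\in\mathbb R$, we set
\[
\mathcal M_j:=t_j(\lambda-s\log t_j)-\tfrac N2-sU_j,\qquad
\mathcal F_j:=\begin{cases}z_jf_j'(z_j)+\frac{1-s}2\,t_j&\text{if }z_j\in D^2,\\ \Im\big(z_jf_j'(z_j)\big)&\text{if }z_j\in S^1.\end{cases}
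\]
The case of geometric interest is $s=1$. With $\tau=2e^{-\lambda}$, the equations $\mathcal M_j=\mathcal F_j=0$ then express that $\tau(N/2+U)$ matches the end of a vertical catenoid of waist $\tau t_j$ at $z_j$.

Write $|U|_*$ for the maximum of $|U|$ on $\{|z|\le1-30/N\}$. Let $\mathcal U_s$ be the set of parameters (chain, $t$, $\lambda$, $a$) such that the chain belongs to $\mathcal C_1$ and
\[
1/2<t_j<2,\qquad N/4<\lambda<N,\qquad|U|_*<N^{1/4}.
\]
The last condition bounds $f'(0)$ and gives $|a|\le CN$. The map
\[
\mathcal E_s:=\big(\epsilon,\ (\mathcal M_j)_{j\ge1},\ (\mathcal F_j)_{j\ge2}\big)
\]
has as many real components as there are parameters.

Let $z$ be a point of the closed disk and let $z_j$ be the closest singular point. If $|z|>1-30/N$, compare $U(z)$ term by term with the value of $U$ at the radial projection of $z$ on the circle of radius $1-30/N$. Since $\sum_{l\ne j}|z-z_l|^{-1}\le CN\log N$, we get, for all $z$,
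\begin{equation}\label{Ubound}
\big|U(z)-t_j\log\min(1,N|z-z_j|)\big|\le|U|_*+C\log N .
\end{equation}

\subsection{A priori estimates}

\begin{proposition}\label{apriori}
There exists $c_0>0$ such that the following holds for $N$ large and $s\in[0,1]$. At any point of $\overline{\mathcal U_s}$ where $|\mathcal E_s|\le N^{-10}$, we have
\[
|U|_*+|\lambda-N/2|+N|t_j-1|\le C\log N,
\]
and each of the inequalities (a)--(d) holds with a margin $c_0$.
\end{proposition}

\begin{proof}
Let $\mathcal S[h]$ be the holomorphic function in $D^2$ which is real at $0$ and has real part $h$ on $S^1$. Set
\[
\Psi:=zf'-\tfrac N2-\epsilon z,\qquad\Lambda:=sz\,\mathcal S[U^2]'-2is\,\mathcal S[U\Im(\epsilon z)].
\]
By \eqref{robin}, $\Psi=sU-i(\partial_\theta U+\Im(\epsilon z))$ on $S^1$. Hence $\Psi^2-\Lambda$ is real there, and it extends by reflection. Near a point $z_j\in S^1$, the function $U^2$ and its scaled derivatives are $O(\log^2|z-z_j|)$, so $\Lambda=O(|z-z_j|^{-3/2})$. Thus $\Psi^2-\Lambda$ is a rational function with double poles:
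\begin{equation}\label{loop}
\Psi^2-\Lambda=C_0+\sum_l\Big(t_l^2\,\frac{zz_l}{(z-z_l)^2}+t_l\psi_l\,\frac{z+z_l}{z-z_l}\Big),\qquad C_0\in\mathbb R .
\end{equation}
The sum runs over the $N$ distinct points $z_j$ and $1/\bar z_j$. For $z_j\in D^2$, expanding $\Psi$ at $z_j$ gives
\[
\psi_j=\mathcal F_j+\tfrac12(st_j-N)-\epsilon z_j,
\]
and the reflected point has coefficients $t_j$ and $-\bar\psi_j$.

For $z_j\in S^1$, we claim that $\psi_j=i(\mathcal F_j-\Im(\epsilon z_j))$. Rotate so that $z_j=1$, and write $h^*(z)=\overline{h(\bar z)}$. The function $\Psi-\Psi^*$ is holomorphic at $1$, with value $2i(\mathcal F_j-\Im\epsilon)$, while $\Psi+\Psi^*\sim2t_j/(z-1)$. The function $U-U^*$ is smooth near $1$ and vanishes there. So $U^2-U^{*2}$ is H\"older continuous near $1$, and $\Lambda-\Lambda^*=o(1/(1-z))$ along the radius. Since $\psi_j$ is imaginary, subtracting from \eqref{loop} its starred version proves the claim.

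Now evaluate \eqref{loop} at $z=0$, where $\Psi=-N/2$. The real part gives $C_0=N^2/4$. The imaginary part gives $\psi_1=O(N^{-9})$, although we made no assumption on $\mathcal F_1$.

Let $\delta:=1-|z|$. By \eqref{Ubound}, the mean of $U^2$ on any arc of length $1/N$ is $O(N^{1/2})$. Therefore
\begin{equation}\label{Lam}
|\Lambda|\le CN^{1/2}\big(\delta^{-1}+N^{-1}\delta^{-2}\big).
\end{equation}
Assume that $\delta\ge30/N$, and group each interior point with its reflection in \eqref{loop}. We obtain
\[
|\Psi^2-N^2/4|\le C/\delta+CN^{1/2}/\delta+C\sum_j|z-z_j|^{-2}\le CN/\delta .
\]
Since $\Psi(0)=-N/2$, continuity gives $|\Psi+N/2|\le C/\delta$. Hence $|f'|\le C/\delta$. As $U(0)=O(1)$, integration yields $|U|_*\le C\log N$. By \eqref{Ubound}, the bound on $\mathcal M_j$ becomes $t_j\lambda=N/2+O(\log N)$. Averaging over $j$ gives the estimates for $\lambda$ and $t_j$.

Suppose finally that, along a sequence with $N\to\infty$, the margin in one of (a)--(d) tends to $0$. Rotate so that the low site of the corresponding letter has real part $0$. A subsequence of the chains converges locally to a chain in which one inequality is an equality. Consider $S_N(\zeta):=\frac{2i}N\Psi(e^{2i\zeta/N})$. The formula for $f$ shows that $S_N'$ converges to $-\sum_Z(\zeta-q)^{-2}$, locally uniformly in the closed upper half plane away from the sites. Indeed, $t_j\to1$, and the terms coming from $R_s$ and $a$ contribute $O(\log N/N)$. The values $S_N(20i)$ are bounded, and $\Im S_N=2sU/N\to0$ on the real axis. So a subsequence of $S_N$ converges to a meromorphic function $S$ which is real on the real axis.

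Multiply \eqref{loop} by $-4/N^2$ and let $N\to\infty$ with $\Im\zeta>0$ fixed. By \eqref{Lam}, the term $\Lambda$ disappears, and we obtain \eqref{ric} with $\kappa=1$. This contradicts Proposition \ref{strict}.
\end{proof}

\subsection{The degree}

\begin{proposition}\label{degree}
For $N$ large, the Brouwer degree of $\mathcal E_1$ on $\mathcal U_1$ is $\pm1$.
\end{proposition}

\begin{proof}
By Proposition \ref{apriori}, the degree of $\mathcal E_s$ on $\mathcal U_s$ does not depend on $s$. Take $s=0$. Then $\Lambda=0$, so at a zero of $\mathcal E_0$ the bound $|U|_*\le C\log N$ follows from \eqref{loop} with no assumption on $|U|_*$. By excision, we may replace the condition on $|U|_*$ by $|a|<N^2$.

The equations $\epsilon=\mathcal M_j=0$ now have the unique nondegenerate solution $a=0$, $t_j=1$, $\lambda=N/2$. Up to constant factors, the remaining components are the values at $\kappa=1$ of
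\[
F_j:=\sum_{l\ne j}\frac1N\cot\frac{\zeta_j-\zeta_l}N+\begin{cases}i\kappa&\text{if }\Im\zeta_j>0,\\0&\text{if }\Im\zeta_j=0,\end{cases}\qquad j\ge2 .
\]
Here $\zeta_l$ runs over the $N$ points of $Z$ in one period.

Suppose that these $F_j$ vanish for some $\kappa\ge1$. Then $F_1=0$ too, by antisymmetry of the cotangent. Moreover $S:=\sum_l\frac1N\cot\frac{\zeta-\zeta_l}N$ satisfies \eqref{ric}, because the two sides of the second equation are periodic, have the same polar parts and tend to $0$ at $\pm i\infty$. By Proposition \ref{strict}, there is no zero on $\partial\mathcal C_\kappa$. Hence the degree of $F$ on $\mathcal C_\kappa$ does not depend on $\kappa$.

To let $\kappa\to\infty$, we use the coordinates
\[
x_c=\Re q_c,\qquad\eta_c=\eta(q_c),\qquad\sigma_c+ik_c=\kappa(p_c-x_c).
\]
For $\kappa>20$ the second inequality in (d) is automatic, and $\mathcal C_\kappa$ becomes a fixed domain. We replace $F$ by an equivalent system. It consists of $\Im F_j/\kappa$ for non real sites, of $\Re F_j/\kappa$ for tops, and, for each letter but the first, of the sum of $2w_j\Re F_j$ over its sites. This system converges uniformly to a decoupled one, which we now solve.

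For a letter $2$, the limit equation is $1-1/(2\eta_c)=0$. For a letter $4$, the horizontal equation is $\sigma_c$ times a positive function. When $\sigma_c=0$, the vertical equations say that $(\eta_c,k_c)$ is a critical point of
\[
\tfrac12\log(\eta k)+\log(k^2-\eta^2)-\eta-k .
\]
This function has negative definite Hessian. Its critical point is $\eta=\frac32(1-2^{-1/2})$, $k=\frac32(1+2^{-1/2})$, which satisfies (b)--(d) strictly.

The last equations say that $(x_c)$ is a critical point of
\[
\sum_{c<c'}m_cm_{c'}\log\sin\frac{x_{c'}-x_c}N
\]
on the simplex $0=x_1<x_2<\dots<\pi N$. This function has negative definite Hessian and tends to $-\infty$ at the boundary, so it has exactly one critical point. There, $S=\sum_c\frac{m_c}N\cot\frac{x-x_c}N$ satisfies $S^2+1=\sum_{c\in\mathbb Z}m_c^2(x-x_c)^{-2}$. Evaluating at a zero of $S$ between $x_c$ and $x_{c+1}$ shows that $x_{c+1}-x_c>2$.

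Thus the limit system has exactly one zero, which is interior and nondegenerate.
\end{proof}

\section{Catenoidal bridges and necks}

Following \cite[Section 3]{FPZ}, we parametrize the ball by $(z,x_3)\mapsto A\,(z,B\sinh x_3)$, where
\[
B:=\tfrac12(1+|z|^2),\qquad A:=\big(1+B(\cosh x_3-1)\big)^{-1}.
\]
The Euclidean metric becomes $A^2(|dz|^2+B^2dx_3^2)$. It is conformal to $\hat g:=B^{-2}|dz|^2+dx_3^2$, for which the boundary $|z|=1$ is totally geodesic. The graph $x_3=v(z)$ has area density
\begin{equation}\label{dens}
A^2\sqrt{1+B^2|\nabla v|^2}=1+\tfrac12B^2|\nabla v|^2-Bv^2+O(v^4+|\nabla v|^4).
\end{equation}
Its mean curvature is $L_{gr}v:=\Delta(Bv)$, up to terms of order at least three. It is orthogonal to $S^2$ if $\partial_rv=0$ on $S^1$.

\medskip

Take $s=1$ and parameters in $\overline{\mathcal U_1}$. Set
\[
\tau:=2e^{-\lambda},\qquad\tau_j:=t_j\tau,\qquad\rho:=\tau^{3/4},\qquad d:=N^{-2}.
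\]
Since $\tau$ is exponentially small, powers of $N$ are harmless. We write $x\lesssim y$, or $x=O^*(y)$, when $|x|\le N^Cy$. Define
\[
v:=\frac\tau B\Big(\frac N2+U-\frac12(|z|^2-1)\Re(\epsilon z)\Big).
\]
Away from the points $z_j$, we have $L_{gr}v=-4\tau\Re(\epsilon z)$ in $D^2$, and $\partial_rv=0$ on $S^1$ by \eqref{robin}.

Near $z_j$ we use the coordinate $\omega_j:=z-z_j$ if $z_j\in D^2$, and $\omega_j:=-i\log(z/z_j)$ if $z_j\in S^1$. In the second case the disk corresponds to $\Im\omega_j\ge0$. With $B_j:=B(z_j)$, we have for $\tau_j\le|\omega_j|\le4d$
\begin{equation}\label{match}
v=\frac{\tau_j}{B_j}\log\frac{2|\omega_j|}{\tau_j}+\mu_j+O^*(\tau|\omega_j|),\qquad B_j\mu_j=-\tau\mathcal M_j+O(\tau|\epsilon|),
\end{equation}
and the expansion can be differentiated. Fix a cut-off function $\chi$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and put $\chi_j^\varrho:=\chi(|\omega_j|/\varrho)$. Let $M$ be the union of the graphs of $V$ and $-V$ over the complement of the sets $\{|\omega_j|<\tau_j\}$, where
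\[
V:=\Big(1-\sum_j\chi_j^\rho\Big)\Big(v-\sum_j\mu_j\chi_j^d\Big)+\sum_j\chi_j^\rho\,\frac{\tau_j}{B_j}\operatorname{arccosh}\frac{|\omega_j|}{\tau_j}.
\]
This is a smooth immersed surface, orthogonal to $S^2$. It has $n$ boundary components and Euler characteristic $2(1-g)-n$, hence genus $g$. For $|\omega_j|\le\rho$ it is the catenoid, or half-catenoid,
\[
(\omega_j,B_jx_3)=\tau_j(\cosh\sigma\,e^{i\theta},\sigma).
\]

We orient $M$ by the normal which points upward on the graph of $V$, and we only consider functions which are even under $x_3\mapsto-x_3$. Let $\gamma:=\min(d,\min_j|\omega_j|)$. Denote by $\|\varphi\|_{l,\nu}$ the supremum over $M$ of $\gamma^{-\nu}$ times the $\mathcal C^{l,1/2}$ norm of $\varphi$ on the unit ball of the metric $\gamma^{-2}g_M$.

\begin{lemma}\label{error}
The mean curvature of $M$ is
\[
H(M)=-4\tau\Re(\epsilon z)-\sum_j\mu_jL_{gr}\chi_j^d+E,\qquad\|E\|_{0,-3/2}\lesssim\tau^{9/8}.
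\]
\end{lemma}

\begin{proof}
In the coordinates $(\omega_j,B_jx_3)$, the ambient metric is Euclidean at the origin and has bounded derivatives. So $E=O(1)$ where $\gamma\le\rho$, and $\rho^{3/2}=\tau^{9/8}$. Where $\gamma\ge\rho$, the nonlinear terms are $O^*(\tau^3\gamma^{-4})$, and $\tau^3\rho^{-5/2}=\tau^{9/8}$. Where $\rho\le\gamma\le2\rho$, the two functions being glued differ by $O^*(\tau\rho+\tau^3\rho^{-2})$, by \eqref{match}. This contributes $O^*(\tau^{9/8})$ as well. The same bounds hold for scaled derivatives.
\end{proof}

Let $\varphi$ be a function on $M$ with vanishing Neumann data and $\|\varphi\|_{2,1/2}\le\tau$. Let $M_\varphi$ be its normal graph for the metric $\hat g$. Since $|z|=1$ is totally geodesic, $M_\varphi$ has its boundary on $S^2$ and is orthogonal to $S^2$. We expand its Euclidean mean curvature as
\[
H(M_\varphi)=H(M)+\mathcal L\varphi+Q(\varphi).
\]
After rescaling by $1/\gamma$, the surface $M$ has uniformly bounded geometry. Since $\gamma\ge\tau/2$, this gives
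\begin{equation}\label{Q}
\|Q(\varphi)-Q(\varphi')\|_{0,-3/2}\lesssim\tau^{-1/2}\big(\|\varphi\|_{2,1/2}+\|\varphi'\|_{2,1/2}\big)\|\varphi-\varphi'\|_{2,1/2}.
\end{equation}
The same rescaling gives two comparisons, for operator norms from $\|\cdot\|_{2,1/2}$ to $\|\cdot\|_{0,-3/2}$. Where $\gamma\ge\tau^{7/8}$, the graphs are $O^*(\tau^{1/8})$ close to horizontal, so $\mathcal L-L_{gr}=O^*(\tau^{1/8})$. Where $|\omega_j|\le2\tau^{5/8}$, the surface is $O^*(\tau^{1/4})$ close to the catenoid, so $\mathcal L-L_j=O^*(\tau^{1/4})$, with
\[
L_j:=\frac{B_j}{\tau_j^2\cosh^2\sigma}\big(\partial_\sigma^2+\partial_\theta^2+2\sech^2\sigma\big).
\]

\section{Linear analysis}

\begin{proposition}\label{linear}
There are linear maps $h\mapsto(\mathcal Ph,\mathcal Rh,b,c_j,e_j)$, where $\mathcal Ph$ has vanishing Neumann data, $b\in\mathbb C$, $c_j\in\mathbb R$, and $e_j\in\mathbb C$ is real if $z_j\in S^1$, such that
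\[
\mathcal L\mathcal Ph=h+\mathcal Rh+\Re(bz)+\sum_jc_jL_{gr}\chi_j^d+\sum_j\chi_j^{\tau_j}\Re(e_j\omega_j),
\]
\[
\|\mathcal Ph\|_{2,1/2}+|b|+|c_j|\lesssim\|h\|_{0,-3/2},\qquad\|\mathcal Rh\|_{0,-3/2}\lesssim\tau^{1/16}\|h\|_{0,-3/2}.
\]
\end{proposition}

\begin{proof}
Assume that $\|h\|_{0,-3/2}=1$. Split $h$ into the pieces $h_j:=\chi_j^\rho h$ and $h_0:=h-\sum h_j$.

\emph{In the disk.} The function
\[
G(z,z'):=\Re\big(\log(z-z')+\log(1-\bar z'z)+1+R_1(\bar z'z)-(|z|^2-1)\bar z'z\big)
\]
satisfies $\Delta G=2\pi\delta_{z'}-8\Re(\bar z'z)$, with $\partial_rG=G$ on $S^1$ and $|\nabla G|\le C/|z-z'|$. So $\varphi_0:=(2\pi B)^{-1}\int G(\cdot,z')h_0(z')\,dz'$ has vanishing Neumann data and solves $L_{gr}\varphi_0=h_0+\Re(bz)$. Moreover
\[
|b|+|\varphi_0|\lesssim1,\qquad|\nabla\varphi_0|\lesssim\max(\gamma,\rho)^{-1/2}.
\]
Put $c_j:=-\varphi_0(z_j)$ and $\tilde\varphi_0:=\varphi_0+\sum c_j\chi_j^d$. Then $\tilde\varphi_0\lesssim\gamma\max(\gamma,\rho)^{-1/2}$.

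\emph{On the catenoids.} In the case of a bridge, we first extend $h_j$ evenly to the whole catenoid. We solve $L_j\varphi_j=h_j+\chi_j^{\tau_j}\Re(e_j\omega_j)$ mode by mode in $\theta$. The equations are
\[
u''+(2\sech^2\sigma-l^2)u=\tilde h,
\]
where $\tilde h$ is even and compactly supported. For $|l|\ne1$ it is bounded by $C\beta$, with $\beta:=\min(\tau_j\cosh\sigma,\rho)^{1/2}$.

For $|l|\ge2$, the function $Cl^{-2}\beta$ is a barrier, so it bounds the decaying solution. For $l=0$ we take $u(0)=u'(0)=0$. The homogeneous solutions are $\tanh\sigma$ and $1-\sigma\tanh\sigma$, so $|u|\le C(1+|\sigma|)\beta$. For $|l|=1$ we choose $e_j$ so that $\tilde h$ is orthogonal to $\sech\sigma$. The bound $|\tilde h|\le C\beta$ then holds again, and
\[
u(\sigma)=-\sech\sigma\int_0^\sigma\cosh^2\sigma'\int_{\sigma'}^\infty\sech\sigma''\,\tilde h(\sigma'')\,d\sigma''\,d\sigma'
\]
is an even solution with $|u|\le C\beta$. Since $|\sigma|\le CN$ on $M$, we obtain $\varphi_j\lesssim\min(\gamma,\rho)^{1/2}$ there.

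\emph{Patching.} By Schauder estimates, the bounds on $\tilde\varphi_0$ and $\varphi_j$ extend to scaled derivatives. Set
\[
\mathcal Ph:=\Big(1-\sum_j\chi_j^{\tau^{7/8}}\Big)\tilde\varphi_0+\sum_j\chi_j^{\tau^{5/8}}\varphi_j .
\]
The cut-off functions produce errors $O^*((\tau^{7/8}/\rho)^{1/2})$ and $O^*((\rho/\tau^{5/8})^{1/2})$, and both are $O^*(\tau^{1/16})$. Replacing $L_{gr}$ and $L_j$ by $\mathcal L$ produces errors $O^*(\tau^{1/8})$.
\end{proof}

\section{The fixed point argument}

\subsection{The exact matching conditions}

By Lemma \ref{error}, Proposition \ref{linear} and \eqref{Q}, the map $h\mapsto-E-\mathcal Rh-Q(\mathcal Ph)$ is a contraction of a ball of radius $O^*(\tau^{9/8})$. Let $h$ be its fixed point and let $\varphi:=\mathcal Ph$. Then
\begin{equation}\label{Hfinal}
H(M_\varphi)=\Re\big((b-4\tau\epsilon)z\big)+\sum_j(c_j-\mu_j)L_{gr}\chi_j^d+\sum_j\chi_j^{\tau_j}\Re(e_j\omega_j),
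\end{equation}
and $\|\varphi\|_{2,1/2}+|b|+|c_j|\lesssim\tau^{9/8}$.

Identify the surfaces $M$ for nearby parameters by diffeomorphisms. All the maps above are given by explicit formulas, so the Arzel\`a--Ascoli theorem and the uniqueness of $h$ show that $\varphi\in\mathcal C^2$, $b$ and $c_j$ depend continuously on the parameters. Define
\[
\tilde\epsilon:=\epsilon-b/(4\tau),\qquad\tilde{\mathcal M}_j:=B_j(c_j-\mu_j)/\tau .
\]

Let $\Gamma_j$ be the curve on the upper sheet of $M_\varphi$ which lies over $|\omega_j|=3d$. Near $\Gamma_j$, the surface is the graph of a function which is $O^*(\tau^{9/8})$ close to $v$ in $\mathcal C^1$. The \emph{flux} of a Killing field through $\Gamma_j$ is the integral of its component along the conormal pointing away from the neck.

Assume first that $z_j\in D^2$. In Euclidean coordinates, the sheet is the graph of $u=\tau(N/2+U)$, up to $O^*(\tau^{9/8}+\tau|\epsilon|)$. With $\mathbf n$ the outer normal to the circle $|\omega_j|=3d$, the fluxes of the horizontal translations form the vector
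\[
\int\big(\tfrac12|\nabla u|^2\,\mathbf n-\partial_{\mathbf n}u\,\nabla u\big)=-2\pi\tau\tau_j\,\overline{f_j'(z_j)},
\]
up to $O^*(\tau^{17/8}+\tau^2|\epsilon|)$.

Assume now that $z_j\in S^1$, and consider the field $K$ of rotations about the vertical axis. By \eqref{dens}, its flux is, up to $O^*(\tau^{17/8})$, the integral over $|\omega_j|=3d$ of the normal component of
\[
\big(\tfrac12B^2|\nabla v|^2-Bv^2\big)K-B^2(K\cdot\nabla v)\nabla v .
\]
This field is tangent to $S^1$, and its divergence is $-B(K\cdot\nabla v)L_{gr}v$. We may therefore shrink the arc to $z_j$, at the cost of $O^*(\tau^2|\epsilon|)$. Split $v$ into $w_j\tau_jG(\cdot,z_j)/B$ and a function $v_j$ which is smooth near $z_j$. The first part is symmetric about the radius through $z_j$, so the terms quadratic in it cancel. The cross terms tend to $-\pi\tau_j\,K\cdot\nabla v_j(z_j)=\pi\tau\tau_j\mathcal F_j+O^*(\tau^2|\epsilon|)$.

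In both cases we can normalize the fluxes to obtain continuous functions $\tilde{\mathcal F}_j$, which vanish exactly when the fluxes do, and such that
\[
\tilde\epsilon-\epsilon\lesssim\tau^{1/8},\qquad|\tilde{\mathcal M}_j-\mathcal M_j|+|\tilde{\mathcal F}_j-\mathcal F_j|\lesssim\tau^{1/8}+|\epsilon| .
\]
Let $\tilde{\mathcal E}:=(\tilde\epsilon,(\tilde{\mathcal M}_j)_{j\ge1},(\tilde{\mathcal F}_j)_{j\ge2})$. At a zero of a convex combination of $\mathcal E_1$ and $\tilde{\mathcal E}$, we have first $\epsilon\lesssim\tau^{1/8}$ and then $\mathcal E_1\lesssim\tau^{1/8}$. By Proposition \ref{apriori}, such a zero is not on $\partial\mathcal U_1$. By Proposition \ref{degree}, $\tilde{\mathcal E}$ has a zero. We fix one and call $\Sigma_\bm$ the corresponding surface $M_\varphi$. Note that $\epsilon\lesssim\tau^{1/8}$ and $\mu_j\lesssim\tau^{9/8}$, and that the conclusions of Proposition \ref{apriori} hold.

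\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:words}]
\emph{Minimality.} Only the last sum remains in \eqref{Hfinal}. For $j\ge2$, apply the first variation formula to the part of the surface bounded by $\Gamma_j$ and its mirror image. Use horizontal translations for a neck, and use $K$, which is tangent to $S^2$, for a bridge. Since the fluxes vanish, $\chi_j^{\tau_j}\Re(e_j\omega_j)$ is orthogonal to the normal components of these fields. Up to sign and an error $o(1)$, these components are $\sech\sigma\cos\theta$ and, for a neck, $\sech\sigma\sin\theta$. Hence $e_j=0$. The same formula, applied to $K$ on the whole surface, then gives $e_1=0$. So $\Sigma_\bm$ is minimal and orthogonal to $S^2$, and therefore smooth. By the maximum principle, its interior lies in $B^3$.

\emph{Embeddedness and convergence.} Where $\gamma\ge\rho$, \eqref{Ubound} gives
\[
Bv\ge\tau\big(\tfrac N2-\tfrac34\lambda-C\log N\big)\ge\tau N/10 .
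\]
Since $\varphi\lesssim\tau^{9/8}\gamma^{1/2}$, the surface consists there of two disjoint graphs. Where $\gamma\le2\rho$, it is a graph over the catenoid which is $\mathcal C^1$ small at the scale $\tau$. So $\Sigma_\bm$ is embedded. The graphs are $O^*(\tau)$ in size and all the $z_j$ are within $20/N$ of $S^1$. Elliptic estimates then give (2).

\emph{Area.} The areas of $M_\varphi$ and $M$ differ by $O^*(\tau^{9/4})$, by the bounds on $H(M)$ and $\varphi$. We compare the upper half of $M$ with the unit disk, up to errors $O^*(\tau^{17/8})$. By \eqref{dens}, \eqref{match} and an integration by parts, the excess of area over the region $\gamma\ge\rho$ is
\[
\int_{\gamma\ge\rho}\big(\tfrac12B^2|\nabla v|^2-Bv^2\big)=-\pi\sum_jw_j\tau_j^2\log\frac{2\rho}{\tau_j}.
\]
The excess of the catenoid over the region $|\omega_j|\le\rho$ is $\pi w_j\tau_j^2(\log(2\rho/\tau_j)-\frac12)$. The variation of the ambient metric changes it only by $O^*(\tau^2\rho)$. Hence
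\[
\operatorname{Area}(\Sigma_\bm)=2\pi-\pi\sum_jw_j\tau_j^2+O^*(\tau^{17/8}).
\]
Since $\lambda=N/2+O(\log N)$, this completes the proof of (1).

\emph{Congruences.} Let $I\in O(3)$ map $\Sigma_\bm$ to $\Sigma_{\bm'}$. For both surfaces, the vertical axis is the eigenspace for the least eigenvalue of the quadratic form $\mathbf e\mapsto\int\langle x,\mathbf e\rangle^2$. So $I$ acts on the horizontal disk by a rotation or a reflection. The surface $\Sigma_\bm$ meets this disk along $g$ closed curves and $n$ arcs, one within $3\tau$ of each $z_j$.

Now (a)--(d) hold with a margin $c_0$, and $N\tau\to0$. By (b) and (c), $I$ sends tops to tops and low sites to low sites of the same kind, real or not. By (a), it preserves or reverses the cyclic order of the low sites. By (d), it sends the base of a top to the base of its image. So it carries $\bm$ to $\bm'$. If $\bm=\bm'$ has no symmetry, then $I$ acts on the disk by a rotation which preserves an arc, hence trivially. This proves (3).
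\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count}]
There are $\binom{g+n}g$ sequences made of $n$ letters $1$ and $g$ letters $2$. All are admissible, and at most $2(g+n)$ of them are equivalent to a given one under cyclic permutation and reversal. This gives the binomial bound.

For the other bound, let $L=10^5$ and consider the admissible words
\[
1^n\,2^L\,W\,2^L ,
\]
where exponents denote repetition and $W$ is a concatenation of the blocks $(2)$ and $(4,2)$. These blocks contribute $1$ and $3$ to the genus. The number $a_l$ of words $W$ which contribute $l$ satisfies $a_0=a_1=a_2=1$ and $a_l=a_{l-1}+a_{l-3}$. Since $1.465^3<1.465^2+1$, we have $a_l\ge1.465^{\,l-2}$. The $1$'s form a single block, so at most two of these words are equivalent to a given one. Therefore, for $g$ larger than an absolute constant $g_0$ and for every $n\ge1$,
\[
\mathcal N(g,n)\ge\tfrac12\,1.465^{\,g-2L-2}\ge1.46^{\,g}.
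\]
For $2\le g\le g_0$, the binomial bound is at least $(g+n-1)/4$, which exceeds $1.46^{g_0}$ once $N_0$ is large. For $g\le1$ we have $\lfloor1.46^g\rfloor=1$, and Theorem \ref{thm:words} provides a surface.
\end{proof}

\end{document}
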